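\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\begin{document}

\title{\bf A Structure Theorem for K\"ahler Manifolds of Almost Nonnegative Bisectional Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract } We prove that a compact K\"ahler manifold of diameter one whose holomorphic bisectional curvature is at least $-\eps(n)$ fibers smoothly over a finite \'etale quotient of a complex torus. The fibers are Fano manifolds that deform to Fano manifolds with nef tangent bundle. No lower volume bound and no upper curvature bound is assumed.

\begin{center}{\bf\large 1. Introduction}\end{center}

Let $(M,g)$ be a compact connected K\"ahler manifold of complex dimension $n$. We write $BK\ge\kappa$ if $R(X,\overline X,Y,\overline Y)\ge\kappa|X|^2|Y|^2$ for all $(1,0)$-vectors $X,Y$. Mori \cite{Mori} and Siu--Yau \cite{SY} proved the Frankel conjecture, that positive bisectional curvature characterizes $\mathbb{CP}^n$. The case $BK\ge0$, known as the generalized Frankel conjecture, was settled by Mok \cite{Mok}, and Gu \cite{Gu} later found a short proof by the Ricci flow. In that case the universal cover of $M$ is biholomorphic to the product of a Euclidean space and a compact Hermitian symmetric space.

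One would like to know how much of this structure survives under the scale invariant condition
\begin{equation}
BK\ge-\eps\,\diam(M,g)^{-2},\tag{1.1}
\end{equation}
with $\eps$ small. This problem was studied by Fang \cite{Fa}, who conjectured that a simply connected manifold of almost nonnegative bisectional curvature is diffeomorphic to a compact Hermitian symmetric space. Huang \cite{Hu} proved this when $\eps$ is allowed to depend on an upper bound for the sectional curvature. Bamler, Cabezas-Rivas and Wilking \cite[Corollary 3]{BCRW} showed that $M$ is diffeomorphic to a K\"ahler manifold with $BK\ge0$ when $\eps$ is allowed to depend on a lower bound for $\mathrm{vol}/\diam^{2n}$. Lee and Tam \cite{LT} developed the corresponding local noncollapsed theory.

These extra hypotheses give a Ricci flow on a definite time interval. Without them the flow can become singular arbitrarily soon, as it does on a long thin convex sphere or on the product of a torus with a small $\mathbb{CP}^1$. The purpose of this paper is to obtain a structure theorem from (1.1) alone.

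\vskip0.3cm\noindent{\bf Theorem 1.1} \emph{For every $n$ there is $\eps(n)>0$ with the following property. If $(M^n,g)$ satisfies (1.1) with $\eps=\eps(n)$, then there is a holomorphic submersion $\pi:M\to B$ such that}

(i) \emph{$B$ is a finite \'etale quotient of a complex torus;}

(ii) \emph{every fiber is a Fano manifold, and is deformation equivalent to a Fano manifold with nef tangent bundle.}

\vskip0.3cm The base or the fibers may be points.

\vskip0.3cm\noindent{\bf Corollary 1.2} \emph{Let $M$ be as in Theorem 1.1.}

(a) \emph{If $M$ is simply connected or has nonzero Euler characteristic, then $M$ is Fano and deforms to a Fano manifold with nef tangent bundle. Such $M$ have finitely many diffeomorphism types in each dimension.}

(b) \emph{If $M$ is not uniruled, then it is a finite \'etale quotient of a complex torus.}

(c) \emph{$\pi_1(M)$ has a free abelian subgroup of index at most $C(n)$, and the sum of the Betti numbers of $M$ over any field is at most $C(n)$.}

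(d) \emph{If the complex manifold $M$ is simply connected and has a K\"ahler metric satisfying (1.1) for every $\eps>0$, then $T_M$ is nef.}

\vskip0.3cm Part (b) is a K\"ahler form of Gromov's almost flat theorem \cite{Gr} that needs only a one-sided bound. Theorem 1.1 and part (c) are counterparts of the results of Yamaguchi \cite{Ya} and Fukaya--Yamaguchi \cite{FY} on almost nonnegative sectional curvature. Those results do not apply here, since (1.1) gives no lower bound on the sectional curvature. It does bound the Ricci curvature below, but K3 surfaces show that this bound alone is not enough.

We do not prove that the fibers are symmetric, so Fang's conjecture is not completely settled. According to the Campana--Peternell conjecture \cite{CP}, Fano manifolds with nef tangent bundle are rational homogeneous. This is a theorem in dimension at most five (see \cite{Ka}), so fibers of those dimensions are diffeomorphic to rational homogeneous spaces.

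For a vector bundle $E$ and a real $(1,1)$-class $\alpha$, we say that $E\av\alpha$ is nef if the sum of the tautological class and the pull-back of $\alpha$ is nef on $\mathbb P(E)$. Using the boundedness of Fano manifolds, we will reduce Theorem 1.1 to the following statement.

\vskip0.3cm\noindent{\bf Theorem 1.3} \emph{Let $(M_i^n,g_i)$ be compact K\"ahler manifolds of diameter one with $BK\ge-\eps_i$, where $0<\eps_i\to0$. After passing to a subsequence, there are a constant $C$ and holomorphic submersions $M_i\to B_i$ such that $B_i$ is a finite \'etale quotient of a complex torus, and every fiber $F$ is Fano with $T_F\av{C\eps_ic_1(F)}$ nef.}

\vskip0.3cm We never run the Ricci flow on $M$. The fibration comes from a gap in the Harder--Narasimhan filtration of $T_M$, through the theorem of Ou \cite{Ou} and Cao--P\u aun \cite{CaP} on foliations. We smooth the metric on $\pi^*T_B$ by the Hermitian Yang--Mills flow over the fixed manifold $(M,g)$. The estimates for this flow do not involve the volume; they build on work of Hamilton \cite{Ha1,Ha2}, Cao--Ni \cite{CN} and Ni \cite{Ni}. A jet argument, in the spirit of Bost's algebraicity criterion \cite{Bo}, lets us descend the smoothed metric to $B$. There it serves as a barrier for the K\"ahler--Ricci flow. Our treatment of the fibers is a quantitative form of arguments of Demailly--Peternell--Schneider \cite{DPS}.

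\begin{center}{\bf\large 2. The Heat Flow Estimates}\end{center}

In this section $BK\ge-1$ and $\diam\le1$, and positive constants depend only on $n$. Let $\omega=\sqrt{-1}g_{i\bar j}dz^i\wedge d\bar z^j$, $dd^c=\sqrt{-1}\partial\bar\partial$, $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$, and let $\mu$ be the volume measure normalized to have mass one. For a closed real $(1,1)$-form or current $\theta$, let $[\theta]$ be the class of $\theta/2\pi$ and put
$$\deg\theta=\int_M\tr_\omega\theta\,d\mu=\frac{n[\theta][\omega]^{n-1}}{[\omega]^n}.$$
Degrees and slopes of sheaves are normalized in the same way. We write $\Theta_h$ for the curvature of a Hermitian bundle, so that $[\tr\,\Theta_h]=c_1$. Inequalities for $\Theta_h$ are in the sense of Griffiths. Thus $\Theta_h\le\theta$ if and only if $dd^c\log|s|_h^2\ge-\theta$ for all nonzero local holomorphic sections $s$.

Let $P_t=e^{t\Delta}$, with kernel $G$ relative to $\mu$. The Li--Yau estimates for the heat kernel and the first eigenvalue \cite{LY0,LY}, together with volume comparison, give
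\begin{equation}
G\le C_0t^{-n}\quad(0<t\le3),\qquad |G-1|\le Ce^{-ct}\quad(t\ge1).\tag{2.1}
\end{equation}
Hence $|P_1\phi-\int\phi\,d\mu|\le C\|\Delta\phi\|_{L^1}$. If $\Delta\phi\ge-w$ with $w\ge0$, then $\phi\le P_1\phi+\int_0^1P_sw\,ds$ and $P_sw\le Cs^{-1/2}\|w\|_{L^{2n}}$. Therefore
\begin{equation}
\sup\phi\le\int\phi\,d\mu+C\|w\|_{L^{2n}(\mu)}.\tag{2.2}
\end{equation}

Fix $x\in M$ and write $G=G(x,\cdot,t)$, $f=\log G$ and $\ell=\log(C_0t^{-n}/G)\ge0$. We need the estimate of \cite{CN} with an error term of the kind found in \cite{Ha1}.

\vskip0.3cm\noindent{\bf Lemma 2.1} \emph{For $0<t\le2$ we have $dd^cf\ge-\big(t^{-1}+C(1+\ell)\big)\omega$.}

\vskip0.2cm\noindent{\bf Proof.} We may replace $G(x,\cdot,t)$ by $G(x,\cdot,t+\sigma)$ and let $\sigma\to0$ at the end. So assume that $f$ is smooth up to $t=0$. Put $\mathcal L=\partial_t-\Delta-f_{\bar k}\nabla_k-f_k\nabla_{\bar k}$. Then
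$$\mathcal Lf=-|\nabla f|^2,\qquad \mathcal L|\nabla f|^2\le-\tfrac1n(\Delta f)^2+n|\nabla f|^2,$$
$$\mathcal Lf_{i\bar j}=R_{i\bar jk\bar l}f_{l\bar k}-\tfrac12(R_{i\bar k}f_{k\bar j}+f_{i\bar k}R_{k\bar j})+R_{i\bar jk\bar l}f_lf_{\bar k}+f_{ik}f_{\bar k\bar j}+f_{i\bar k}f_{k\bar j}.$$
Diagonalize $f_{i\bar j}$, with least eigenvalue $f_{1\bar1}=-\lambda$. Since
$$\sum_kR_{1\bar1k\bar k}(f_{k\bar k}-f_{1\bar1})\ge-\Delta f-n\lambda,$$
we have $\mathcal L\lambda\le\Delta f+|\nabla f|^2+n\lambda-\lambda^2$ in the barrier sense.

Let $a=2n+2$. Apply the maximum principle to $\frac s{1+ns}|\nabla f|^2+f$, where $s$ is the time elapsed since $t/2$. This gives Hamilton's gradient estimate $t|\nabla f|^2\le a(\ell+n)$. The function $Z=\lambda+t|\nabla f|^2-a\ell$ therefore satisfies $Z\le\lambda+an$. Using $\Delta f-t(\Delta f)^2/n\le n/4t$, we also get
$$\mathcal LZ\le C_1/t+n\lambda-\lambda^2.$$
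Let $b$ be a large constant. For small $t$ we have $Z<1/t+b$. At a first point of equality we would have $\lambda\ge1/t+b-an$ and $-1/t^2\le C_1/t+n\lambda-\lambda^2$. These are incompatible for large $b$. Hence $\lambda\le1/t+b+a\ell$.\hfill$\#$

\vskip0.3cm\noindent{\bf Lemma 2.2} \emph{Let $p\in\{1,2\}$ and $\frac14\le\tau_0\le2$. Let $e_\tau$, $0<\tau\le\tau_0$, be positive measures of mass at most $A$. Suppose that $I(\tau)=\int G(x,\cdot,\tau)\,de_\tau$ satisfies
$$I'\ge-p\int\big(\tau^{-1}+C(1+\ell)\big)G\,de_\tau.$$
Then $\tau^pI(\tau)\le CA$.}

\vskip0.2cm\noindent{\bf Proof.} Since $-G\log G\le1$, the function $Y=\tau^pI$ satisfies
$$Y'\ge-C(1+|\log\tau|)Y-CA.$$
Also $Y(\tau_0)\le CA$ by (2.1). Now integrate backwards from $\tau_0$.\hfill$\#$

\vskip0.3cm\noindent{\bf Proposition 2.3} \emph{Let $\theta$ be a closed positive $(1,1)$-current with $\deg\theta\le d$, where $d>0$. Then the Lelong numbers of $\theta$ are at most $Cd$. Moreover, every smooth $\phi$ with $dd^c\phi\ge-\theta$ satisfies}
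$$\int\exp\Big(\frac cd\Big|\phi-\int\phi\,d\mu\Big|\Big)d\mu\le C.$$

\noindent{\bf Proof.} We may assume $d=1$. As $\theta$ is closed,
$$\frac d{d\tau}\int G\,\tr_\omega\theta\,d\mu=\int\theta_{j\bar i}G_{i\bar j}\,d\mu\ge\int\theta_{j\bar i}f_{i\bar j}G\,d\mu.$$
The two lemmas give $P_\tau(\tr_\omega\theta)\le C/\tau$ for $\tau\le1$. Let $\phi_\theta$ be the solution of $\Delta\phi_\theta=\tr_\omega\theta-\deg\theta$ with mean zero. For $0<\sigma\le1$ we obtain
$$|P_\sigma\phi_\theta|\le C+C\log(1/\sigma),\qquad\|\phi_\theta-P_\sigma\phi_\theta\|_{L^1}\le2\sigma.$$
So $\mu\{|\phi_\theta|>C+1+C\log(1/\sigma)\}\le2\sigma$, and $\int e^{c|\phi_\theta|}d\mu\le C$. This bounds the Lelong numbers, because $\theta-dd^c\phi_\theta$ is smooth. The last assertion follows from $\phi-\int\phi\,d\mu=\phi_{\theta+dd^c\phi}-\phi_\theta$.\hfill$\#$

\vskip0.3cm\noindent{\bf Proposition 2.4} \emph{Let $(E,h)$ be a Hermitian holomorphic bundle of rank at most $n$, with $\Theta_h\ge-\delta\omega$ and $\deg E\le\delta$. If $0<\delta\le\delta_0(n)$, then $E$ has a Hermitian metric $H$ with}
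$$|\Theta_H|\le C\delta,\qquad H\le e^{n\delta}h,\qquad\int\log\frac{\det h}{\det H}\,d\mu=\deg E.$$

\noindent{\bf Proof.} Solve $H^{-1}\partial_tH=-K$ with $H(0)=h$, where $K=g^{i\bar j}\Theta_{i\bar j}$ and $\Theta=\Theta_{H(t)}$. The solution exists for all time \cite{Do}, and we will take $H=H(1)$. The endomorphism $K$ satisfies the heat equation. Hence $K\ge-n\delta$ is preserved, and $\tr K$ has mean $\deg E$. This gives the second and third assertions. By (2.1) it also gives $|K|\le C\delta$ for $t\ge\frac14$. So we may assume $n\ge2$.

We first bound the energy. For $\Phi=\Theta+\delta\omega\,\mathrm{Id}$ we have
$$n(n-1)\,\tr(\Phi\wedge\Phi)\wedge\omega^{n-2}=\big(|K+n\delta\,\mathrm{Id}|^2-|\Phi|^2\big)\omega^n,$$
and the integral of the left side is independent of $t$. At $t=0$, the form $\tr(\Phi\wedge\Phi)+(\tr\,\Phi)^2$ is a positive multiple of the average, over unit vectors $e$, of the squares of the semipositive forms $h(\Phi e,e)$. The Hodge index inequality gives $\int(\tr\,\Phi)^2\wedge\omega^{n-2}\le C\delta^2\int\omega^n$. It follows that
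$$\int|\Theta|^2d\mu\le C\delta^2\qquad(t\ge\tfrac14).$$

In a unitary gauge, $\partial_t\Theta_{i\bar j}=\frac12(\nabla_i\nabla_{\bar j}+\nabla_{\bar j}\nabla_i)K$. Take $G=G(x,\cdot,t_1-t)$. Integration by parts and the Bianchi identity give Hamilton's formula \cite{Ha2}:
$$\frac d{dt}\int|\Theta|^2G\,d\mu=-2\int\Big(\sum_i|\nabla_iK+\Theta_{i\bar k}f_k|^2+\tr(\Theta_{i\bar k}\Theta_{j\bar i})f_{k\bar j}\Big)G\,d\mu.$$
By Lemma 2.1, we may apply Lemma 2.2 with $p=2$, $\tau=t_1-t$ and $\tau_0=t_1-\frac14$. We get
\begin{equation}
\tau^2P_\tau\big(|\Theta(t)|^2\big)\le C\delta^2\qquad(\tfrac12\le t\le1,\ 0<\tau\le1).\tag{2.3}
\end{equation}

Next,
$$(\partial_t-\Delta)\Theta_{i\bar j}=R_{i\bar jk\bar l}\Theta_{l\bar k}-\tfrac12(R_{i\bar k}\Theta_{k\bar j}+\Theta_{i\bar k}R_{k\bar j})+\Theta*\Theta.$$
Expand $\Theta$ in an orthonormal basis of Hermitian endomorphisms. Each coefficient is a real $(1,1)$-form. If its eigenvalues are $a_i$, then the terms containing $R$ contribute $-\sum R_{i\bar ik\bar k}(a_i-a_k)^2\le C\sum a_i^2$ to $(\partial_t-\Delta)|\Theta|^2$. Thus
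\begin{equation}
(\partial_t-\Delta)|\Theta|^2\le C(1+|\Theta|)|\Theta|^2.\tag{2.4}
\end{equation}

Let $Q$ be the maximum of $(t-\frac12)|\Theta|$ on $M\times[\frac12,1]$. We may assume $Q>0$. Let it be attained at $(x_0,t_0)$, and put
$$q=|\Theta|(x_0,t_0),\qquad\tau=\min\{\tfrac12(t_0-\tfrac12),1/q\}.$$
On $[t_0-\tau,t_0]$ we have $|\Theta|\le2q$. So (2.4) and (2.3) give $q^2\le C\delta^2/\tau^2$, that is, $\min\{Q/2,1\}\le C\delta$. For small $\delta$ we conclude that $Q\le C\delta$.\hfill$\#$

\begin{center}{\bf\large 3. The Proof of the Main Theorem}\end{center}

Besides the standard theory of rational curves \cite{Ko}, we use the following results.

\vskip0.2cm(A) (\cite[Corollary 1.5]{CaP}, building on \cite{Ou}.) A foliation of positive minimal slope on a compact K\"ahler manifold is induced by a meromorphic map, and the closure of its general leaf is rationally connected.

(B) (See \cite[Corollary 2.11]{Ho}.) A regular foliation on a compact K\"ahler manifold with a compact rationally connected leaf is given by a submersion with rationally connected fibers. Indeed, all leaves are compact with finite holonomy \cite{Pe}. Their holonomy covers are rationally connected by deformation invariance. These covers have $\chi(\mathcal O)=1$, so the holonomy is trivial.

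(C) (\cite{De}.) Suppose that $u$ is a K\"ahler class on $X$ and that $T_X\av u$ is nef. If a closed positive $(1,1)$-current $\theta$ has all its Lelong numbers at most $a$, then $[\theta]+au$ is nef.

(D) (\cite{KMM}.) Fano manifolds of a given dimension form a bounded family. They carry very free rational curves of bounded anticanonical degree, and any two points are joined by a chain of rational curves of bounded total degree. For a smooth projective morphism onto a compact curve, the relative anticanonical bundle is not ample.

(E) (\cite[Theorem 1.1]{DGG}, after Ko\l odziej.) Let $(B^m,\beta)$ be compact K\"ahler and let $\nu$ be a smooth probability volume form. Suppose that $\int e^{-c(\psi-\sup\psi)}d\nu\le C$ for all $\beta$-plurisubharmonic $\psi$. Then the solution of $(\beta+dd^c\phi)^m=(\int\beta^m)\nu$ has oscillation bounded in terms of $m,c,C$.

\vskip0.3cm\noindent{\bf Proof of Theorem 1.3.} We omit the index $i$ and take it to be large. The constants $c,C>0$ may depend on the sequence but not on $i$. The letter $\delta$ denotes positive numbers that tend to zero as $i\to\infty$.

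\vskip0.2cm\noindent{\bf Step 1. The fibration.}

Let $Q$ be a torsion-free quotient of $T_M$ of rank $r$. It defines a holomorphic section $s$ of $\Omega_M^r\otimes\det Q$. The kernel of $T_M\to Q$ is a subbundle wherever $s\ne0$ (see \cite[Lemma 1.20]{DPS}). The curvature of $\Omega^r_M$ is at most $r\eps\omega$. So for any smooth metric on $\det Q$,
\begin{equation}
\Theta_{\det Q}+r\eps\omega+dd^c\log|s|^2\ge0.\tag{3.1}
\end{equation}
In particular $Q$ has slope at least $-n\eps$.

List the $n$ Harder--Narasimhan slopes of $T_M$ in decreasing order, with multiplicity. Pass to a subsequence along which each converges in $[0,\infty]$. Let $k$ be the number of nonzero limits, and put $m=n-k$. The Harder--Narasimhan filtration has a term $\F$ of rank $k$. Its minimal slope satisfies
\begin{equation}
\mu_{\min}(\F)\ge c,\tag{3.2}
\end{equation}
while all Harder--Narasimhan slopes of $E=T_M/\F$ tend to zero.

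For $Q=E$, the current (3.1) has degree at most $\delta$. By Proposition 2.3 its Lelong numbers are less than one. So $s$ has no zeros and $\F$ is a subbundle. By comparison of slopes, $\mathrm{Hom}(\Lambda^2\F,E)=0$, so $\F$ is integrable. Since this foliation is regular, (A) shows that its general leaf is compact and rationally connected. By (B) there is a submersion
$$\pi:M\to B,\qquad\F=T_{M/B},\qquad E=\pi^*T_B,$$
whose fibers are rationally connected, hence projective. If $k=0$, we take $\pi=\mathrm{id}$.

Let $h$ be the quotient metric on $E$. For a function, or a section of a bundle pulled back from $B$, let $\mathrm{Av}$ denote its average over the fibers with respect to $\omega^k$. Then
$$\beta:=\mathrm{Av}(h)=\frac{\pi_*\omega^{k+1}}{(k+1)\int_F\omega^k}$$
is a K\"ahler form on $B$.

\vskip0.2cm\noindent{\bf Step 2. Two numerical estimates.}

First, we claim that
\begin{equation}
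\deg\pi^*\beta\le m+\delta,\tag{3.3}
\end{equation}
and that a very general fiber $F$, with $\alpha=[\omega]|_F$, has the following property:

\vskip0.2cm$(*)$ \emph{There is $x\in F$ such that $\mult_xD\le C$ for every effective $\mathbb Q$-divisor $D$ on $F$ with $\alpha-D$ ample.}

\vskip0.2cm We may assume $k>0$. For $\xi\in H^2(M,\mathbb R)$ near $[\omega]$, put
$$\xi^\circ=\xi-\frac{\pi^*\pi_*\xi^{k+1}}{(k+1)\int_F\xi^k}.$$
This class does not change if a pull-back from $B$ is added to $\xi$, and $\pi_*(\xi^\circ)^{k+1}=0$. All holomorphic $2$-forms on $M$ come from $B$, so $\xi^\circ$ has type $(1,1)$. Let rational classes $\xi$ tend to $[\omega]$. We obtain a sequence of $\pi$-ample $\mathbb Q$-line bundles $A$ with
$$\pi_*c_1(A)^{k+1}=0,\qquad c_1(A)\to[\omega]-\pi^*[\beta].$$
We may assume that $\deg A\le n+1$.

For $l$ large and divisible, $V=\pi_*A^l$ is a vector bundle whose rank $r$ has order $l^k$. By the Grothendieck--Riemann--Roch theorem, $c_1(V)=O(l^k)$. Hence the line bundle $L=A^{lr}\otimes\pi^*\det V^{-1}$ satisfies $c_1(L)/lr\to c_1(A)$.

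Filter $\pi^*V$ by the kernels $V_j$ of the maps to the bundles of $(j-1)$-jets of $A^l$ along the fibers, with $V_0=\pi^*V$. Then $V_j/V_{j+1}$ embeds in $S^j\F^*\otimes A^l$. Taking determinants gives a nonzero section of
$$(\F^*)^{\otimes b}\otimes L,\qquad\mbox{where }b=\sum_{j\ge1}\mathrm{rank}\,V_j.$$
By (3.2), $\deg L\ge\mu_{\min}(\F^{\otimes b})\ge cb$. So for large $l$,
\begin{equation}
b\le Clr.\tag{3.4}
\end{equation}

Choose $x\in M$ at which all these countably many jet maps have their generic rank. Let $F$ be the fiber through $x$, and let $D$ be as in $(*)$. Choose $A$ with $A|_F-D$ ample. As $l\to\infty$, the sections of $A^l|_F$ vanishing on $lD/2$ form a space of dimension at least $(2^{-k}-o(1))r$. So $b\ge(2^{-k}-o(1))\,r\,l\,\mult_xD/2$, and (3.4) proves $(*)$.

To prove (3.3), put $\kappa=\tr\,\Theta_h+n\eps\omega$. This is a closed semipositive form of degree at most $\delta$. There is an inclusion of bundles
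\begin{equation}
\F^*\subset\Omega_M^{m+1}\otimes\det E.\tag{3.5}
\end{equation}
Arguing as for (3.1), the section above shows that $c_1(L)+b[\kappa]$ is pseudoeffective. Divide by $lr$ and pass to the limit, using (3.4). We find that $[\omega-\pi^*\beta+C\kappa]$ is pseudoeffective. Its degree is at most $C$. By Proposition 2.3 and (C), the class
$$\zeta=[\omega']-\pi^*[\beta],\qquad\mbox{where }\omega'=\omega+C\kappa+C\eps\omega,$$
is nef. Since $[\beta]^{m+1}=0$,
$$n\,\pi^*[\beta][\omega]^{n-1}\le n\,\pi^*[\beta][\omega']^{n-1}=\sum_{j\le m}j\binom nj\pi^*[\beta]^j\zeta^{n-j}\le m[\omega']^n.$$
The Khovanskii--Teissier inequality gives $[\omega']^n/[\omega]^n\le(\deg\omega'/n)^n\le1+\delta$. This proves (3.3).

\vskip0.2cm\noindent{\bf Step 3. The fibers.}

In this step $k>0$ and $\delta=n\eps$. An inequality between classes means that their difference is nef. By (3.5), $T_F\av{\delta\alpha}$ is nef for every fiber $F$. We claim that
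\begin{equation}
(*)\quad\Longrightarrow\quad c_1(F)\ge c\,\alpha.\tag{3.6}
\end{equation}

We begin with two observations. Let $X$ be a rationally connected projective manifold of dimension $d\le n$.

First, suppose that $u$ is ample and $T_X\av u$ is nef. By the Fulton--Lazarsfeld inequalities (\cite[Corollary 2.6]{DPS}, \cite[Chapter 8]{La}), every monomial of degree $d$ in $u$ and the Chern classes of $T_X\av u$ lies between $0$ and $(c_1(X)+(d+1)u)^d$. The Riemann--Roch theorem then gives
\begin{equation}
1=\chi(\mathcal O_X)\le C\big(c_1(X)+(d+1)u\big)^d.\tag{3.7}
\end{equation}

Second, let $p:X\to Y$ be the contraction of a $K_X$-negative extremal ray. There is $N=N(n)$ such that \emph{$p$ is a submersion if all rational curves in the ray of anticanonical degree at most $N$ are free.}

To see this, take $N\ge n+1$. Then the ray contains a free curve, so the general fiber of $p$ is Fano of dimension $e>0$. By (D), for suitable $N$ this fiber contains a very free curve of degree at most $N$. Consider the component of the space of one-pointed stable maps to $X$ that contains this curve. All components of its members are free. So its evaluation map to $X$ is smooth and surjective, and irreducible curves are dense in each fiber of the evaluation map.

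The members through a general point sweep out a set of dimension $e$. By properness, those through an arbitrary point $x$ sweep out a set of dimension at least $e$. Thus $T_X$ has at least $e$ positive summands on some irreducible member through $x$. By semicontinuity it has exactly $e$ positive summands on that member and on all nearby ones. These summands form a subbundle, which on a general member is the tangent bundle of the fiber of $p$. So the foliation defined by $p$ is regular near $x$. By (B) it is given by a submersion. This submersion is $p$, since $Y$ is normal and $p$ has relative Picard number one.

Now assume $(*)$. We construct submersions $F=F_0\to F_1\to\cdots$ with Fano fibers, ending at a point. We also construct numbers $0=s_0\le s_1\le\cdots\le C$ and nef classes $\alpha_j$ on $F_j$, with $\alpha_0=\alpha$, such that
$$\alpha_j':=\alpha_j+s_jc_1(F_j)\mbox{ is ample},\qquad T_{F_j}\av{\delta\alpha_j'}\mbox{ is nef},$$
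$$\alpha_j=(s_{j+1}-s_j)c_1(F_j)+\alpha_{j+1}.$$
Here pull-backs are omitted from the notation.

Suppose that $F_j$ has been constructed and has dimension $d>0$. Let $s_{j+1}\ge s_j$ be the largest $s$ for which $\alpha'_j-sc_1(F_j)$ is nef, and put $\tau=s_{j+1}-s_j$. For $a<j$ the class $c_1(F_a)+k\delta\alpha$ is nef on $F$, because $T_{F_a}$ pulls back to a quotient of $T_F$. Hence $2\alpha-\alpha_j\ge(1-k\delta s_j)\alpha$ is ample.

If $\alpha_j^d>t^d$ with $t>0$, then counting sections gives effective $\mathbb Q$-divisors on $F_j$, in classes arbitrarily close to $\alpha_j$, with multiplicity at least $t$ at the image of $x$. So $(*)$ implies $\alpha_j^d\le C$. If $\tau\ge1$, then $c_1(F_j)\le\alpha_j/\tau$, and (3.7) gives $1\le C(\tau^{-1}+\delta)^d$. Thus $s_{j+1}\le C$.

By the cone theorem, $\alpha_j'-s_{j+1}c_1(F_j)$ vanishes on a $K$-negative extremal ray. A rational curve $\Gamma$ in this ray with $c_1(F_j)\cdot\Gamma\le N$ has $\delta\alpha_j'\cdot\Gamma<1$, and is therefore free. So the contraction $F_j\to F_{j+1}$ of the ray is a submersion. The class $\alpha_j'-s_{j+1}c_1(F_j)$ descends to a nef class $\alpha_{j+1}$, and
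\begin{equation}
\alpha_j'=s_{j+1}\,c_1(T_{F_j/F_{j+1}})+\alpha_{j+1}'.\tag{3.8}
\end{equation}

Restrict this fibration over a smooth curve mapping to $F_{j+1}$. Suppose that the relative anticanonical class plus $a$ times the class of a fiber is nef there. Then $a\ge0$. Otherwise the relative anticanonical class, being relatively ample, would be ample, contrary to (D). Apply this to (3.8), once after subtracting a small ample class of $F_{j+1}$, and once after adding $\delta^{-1}$ times a quotient line bundle of $T_{F_{j+1}}$ on the curve. We find that $\alpha'_{j+1}$ is ample and that $T_{F_{j+1}}\av{\delta\alpha'_{j+1}}$ is nef. This completes the construction.

Put $\gamma_j=\alpha_j'+c_1(F_j)\ge\alpha'_j/2$. By descending induction, any two points of $F_j$ are joined by a chain of at most $C$ rational curves, each of $\gamma_j$-degree at most $C$. Indeed, over a rational curve in $F_{j+1}$ there is a section \cite{GHS}. If its relative anticanonical degree exceeds $k$, it deforms with two points fixed, and breaks into vertical curves and a section of smaller degree. So some section has degree at most $k$, and (3.8) bounds its $\gamma_j$-degree. These sections are joined within the Fano fibers by (D).

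Write $\gamma=\gamma_0$. On $F$, the components of such a chain have bounded $\alpha$-degree, so they are free. The chain can therefore be smoothed with one point fixed. Hence, for any effective $\mathbb R$-divisor $D$ and any point $y$, there is an irreducible curve $\Gamma\ni y$, not contained in $D$, with
\begin{equation}
\mult_yD\le D\cdot\Gamma,\qquad\gamma\cdot\Gamma\le C.\tag{3.9}
\end{equation}
Counting sections again, we get $\gamma^k\le C$.

The ample class $\gamma'=c_1(F)+(k+1)\delta\alpha\le\gamma$ has $\gamma'^k\ge c$ by (3.7), and $\gamma'^{k-1}\alpha\le2\gamma^k\le C$. By Siu's criterion \cite[Theorem 2.2.15]{La}, $\gamma'-c'\alpha$ is big for a fixed $c'>0$. An effective $\mathbb R$-divisor in this class has multiplicities at most $C$ by (3.9). So $\gamma'-c'\alpha+C\delta\alpha$ is nef by (C). This proves (3.6).

We have also seen that any two points of a very general fiber are joined by a chain of rational curves of area at most $C$. Taking limits of cycles, the same holds in every fiber. Smoothing these chains as above shows that every fiber satisfies $(*)$. By (3.6), every fiber is Fano and $T_F\av{C\eps c_1(F)}$ is nef.

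\vskip0.2cm\noindent{\bf Step 4. A Hermitian metric on the base.}

From now on $m>0$. Apply Proposition 2.4 to $(E,h)$. We obtain a metric $H$ with $-\delta\omega\le\Theta_H\le\delta\omega$ and $H\le e^\delta h$. Next, we claim that, uniformly,
\begin{equation}
H_x=(1+o(1))H_y\qquad\mbox{whenever }\pi(x)=\pi(y).\tag{3.10}
\end{equation}

By (3.3), Proposition 2.3 and H\"older's inequality, for each fixed $p>0$ we have
\begin{equation}
dd^c\phi\ge-\delta(\omega+\pi^*\beta)\quad\Longrightarrow\quad\int e^{p|\phi-\int\phi\,d\mu|}d\mu\to1.\tag{3.11}
\end{equation}
Define
$$\psi=\log\frac{\det h}{\det H},\qquad q=\log\det H-\mathrm{Av}(\log\det H),$$
$$W(x,y)=\log\Big(\frac1m\tr(H_x^{-1}H_y)\Big),\qquad w(x)=\mathrm{Av}\big(W(x,\cdot)\big).$$
The function $W$ is defined on $M\times_BM$. Up to a constant, it is the logarithm of the squared norm of the identity map between the two pull-backs of $E$. Hence $dd^cW\ge-\delta(\omega_x+\omega_y)$. Fiber integration commutes with $dd^c$, so each of $-\psi$, $\pm q$ and $w$ satisfies the hypothesis of (3.11). Note also that $\int\psi\,d\mu\to0$ and $h\le e^{\psi+\delta}H$.

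Let $\Omega$ be the volume form on $B$ determined by $\exp\mathrm{Av}(\log\det H)$, so that $H^m=e^q\Omega$. Let $\nu$ be the probability measure on $M$ proportional to $\omega^k\wedge\pi^*\Omega$. Then $\mathrm{Av}$ is conditional expectation for $\nu$, and $\nu$ is proportional to $e^{-\psi-q}\mu$. By (3.11), $d\nu/d\mu$ and its inverse tend to $1$ in every $L^p$. Since $\int q\,d\nu=0$, it follows that $\int q\,d\mu\to0$.

Put $S=h^{-1}\pi^*\beta$. Then $\int\tr S\,d\mu\le m+\delta$ by (3.3). Also $\int\tr S^{-1}d\nu=m$, because $\beta=\mathrm{Av}(h)$. Thus the nonnegative function $\tr(S+S^{-1}-2\,\mathrm{Id})$ has integral $o(1)$ against $\min(\mu,\nu)$. So $S\to\mathrm{Id}$ in measure. Hence $H^{-1}\pi^*\beta\to\mathrm{Id}$ in measure as well. Jensen's inequality gives
$$w\le\log\Big(\frac1m\tr(H^{-1}\pi^*\beta)\Big)+\delta.$$
Together with (3.11), this shows that $\int w\,d\mu\le o(1)$ and that $e^w$ is bounded in every $L^p$.

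For $x,y,z$ in one fiber, linear algebra gives
$$W(x,y)\le W(x,z)+W(z,y)+C,$$
$$W(z,y)\le(m-1)W(y,z)+q(y)-q(z)+C.$$
Averaging in $z$, we get $W(x,y)\le w(x)+(m-1)w(y)+q(y)+C$. Therefore
$$\tr_\omega\pi^*\beta\le C\,\tr(H^{-1}\pi^*\beta)\le Ce^w\,\mathrm{Av}\big(e^{\psi+(m-1)w+q}\big).$$
The right side is bounded in every $L^p$. By (2.2), for $a>0$,
\begin{equation}
dd^c\phi\ge-a(\omega+\pi^*\beta)\quad\Longrightarrow\quad\sup\phi\le\int\phi\,d\mu+Ca.\tag{3.12}
\end{equation}

In particular, $|q|\le o(1)$ and $w\le o(1)$ everywhere. By the arithmetic-geometric mean inequality, $W(x,y)\ge(q(y)-q(x))/m\ge-o(1)$. So for each $x$ we have $W(x,y)\le o(1)$ on a subset of its fiber of relative measure greater than $\frac12$. For such $y$, the matrix $H_x^{-1}H_y$ has determinant $1+o(1)$ and trace at most $m+o(1)$. It is therefore $\mathrm{Id}+o(1)$. Any two of these subsets of a fiber meet, and (3.10) follows.

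Define a Hermitian metric on $B$ by $\eta=\mathrm{Av}(H)$, and put $\rho=-dd^c\log\Omega$. Then
\begin{equation}
\pi^*\eta\le(1+\delta)\omega,\qquad\eta\le(1+\delta)\beta,\qquad\eta^m=(1+o(1))\Omega,\tag{3.13}
\end{equation}
\begin{equation}
-\delta\beta\le\rho\le\delta\beta,\qquad\Theta_\eta\le\delta\beta.\tag{3.14}
\end{equation}
Only the last inequality needs comment. For a local holomorphic vector field $s$ on $B$, (3.10) gives $dd^c|s|^2_H\ge-\delta|s|_\eta^2\,\omega$. Fiber integration gives $dd^c|s|^2_\eta\ge-\delta|s|^2_\eta\,\beta$. Now choose $s$ with a prescribed value and vanishing covariant derivative at a given point.

We record two more consequences. The convergence in measure and the $L^p$ bounds for $H^{-1}\pi^*\beta$ give $\int_B\beta^m=(1+o(1))\int_B\Omega$. Also, Proposition 2.3, (3.12) and the bounds on $d\nu/d\mu$ give
$$\int_Be^{-c(\phi-\sup\phi)}\Omega\le C\int_B\Omega$$
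for all smooth $\beta$-plurisubharmonic $\phi$. By regularization this holds for all $\beta$-plurisubharmonic $\phi$.

\vskip0.2cm\noindent{\bf Step 5. The K\"ahler--Ricci flow on the base.}

Fix $\delta\to0$ for which (3.13) and (3.14) hold. By Yau's theorem \cite{Yau} and (E), there is a K\"ahler form $\omega_0=\beta+dd^c\phi_0$ with $|\phi_0|\le C$, such that $\omega_0^m/\Omega$ is a constant tending to one. Evolve it by the K\"ahler--Ricci flow:
$$\omega_t=\beta-t\rho+dd^c\phi,\qquad\partial_t\phi=u:=\log\frac{\omega_t^m}\Omega,\qquad\phi(0)=\phi_0.$$
The flow exists on $[0,1]$, since $\beta-t\rho>0$ there \cite{TZ}. We claim that
\begin{equation}
\omega_t=(1+o(1))\eta\qquad\mbox{on }B\times[0,1].\tag{3.15}
\end{equation}

Write $\tr_t$ and $\Delta_t$ for the trace and Laplacian of $\omega_t$. Regard the identity as a holomorphic section of $(T_B,\omega_t)^*\otimes(T_B,\eta)$. By (3.14) we obtain the Chern--Lu inequality
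$$\Delta_t\log\tr_t\eta\ge\frac{\av{\mathrm{Ric}(\omega_t),\eta}_{\omega_t}}{\tr_t\eta}-\delta\,\tr_t\beta.$$
At $t=0$ we have $\mathrm{Ric}(\omega_0)=\rho$, so the right side is at least $-2\delta\,\tr_0\beta$. At a maximum point of $\log\tr_0\eta-\sqrt\delta\,\phi_0$, this gives $\tr_0\beta\le m/(1-2\sqrt\delta)$. Since $\eta\le(1+\delta)\beta$ and $|\phi_0|\le C$, we conclude that $\tr_0\eta\le m+o(1)$ everywhere.

With $\Box=\partial_t-\Delta_t$, we have
$$\Box u=-\tr_t\rho,\qquad\Box\log\tr_t\eta\le\delta\,\tr_t\beta,\qquad\Box\phi\ge u-m+(1-\delta)\tr_t\beta.$$
Hence $\Box(v-2\delta\phi)\le2\delta(m-u)$ for each of $v=u$, $v=-u$ and $v=\log\tr_t\eta$. Let $U=\sup|u|$ on $B\times[0,1]$, so that $|\phi|\le C+U$. The maximum principle for $v=\pm u$ gives $U\le o(1)+C\delta(1+U)$. So $U\to0$ and $|\phi|\le C$. The third choice of $v$ then gives $\tr_t\eta\le m+o(1)$. As $\omega_t^m=(1+o(1))\eta^m$, this proves (3.15).

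The metrics $\eta_t=e^{-2\delta\phi}\eta$ therefore satisfy
\begin{equation}
\eta_t=(1+o(1))\omega_t,\qquad\Theta_{\eta_t}\le\delta\beta+2\delta\,dd^c\phi\le2\delta\omega_t.\tag{3.16}
\end{equation}

Finally, we claim that the maximum of $t|Rm(\omega_t)|$ on $B\times[0,1]$ tends to zero. Suppose instead that it is at least $a>0$ along a subsequence. Let it be attained at $(x_0,t_0)$, and put $\Lambda=|Rm|(x_0,t_0)\ge a$. The flows $\Lambda\omega_{t_0+s/\Lambda}$, $-a/2\le s\le0$, have $|Rm|\le2$. Shi's estimates bound all derivatives of their curvature for $s\ge-a/4$.

By \cite[Proposition 1.2]{TY}, there are locally biholomorphic maps from a fixed ball in $\mathbb C^m$ to $B$, taking $0$ to $x_0$, under which these metrics pull back to metrics uniformly equivalent to the Euclidean one, with all derivatives bounded. No injectivity radius bound is needed for this. A subsequence converges to a K\"ahler--Ricci flow on a ball, with $|Rm|(0,0)=1$.

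By (3.15) the limit is independent of $s$, so it is Ricci flat. By (3.16), $\log|X|^2$ is plurisubharmonic in the limit for every nonzero local holomorphic vector field $X$. So the limit has nonpositive bisectional curvature. Being Ricci flat, it is flat. This contradiction proves the claim.

Thus the curvature of $(B,\omega_1)$ tends to zero. By (3.13) and (3.15), its diameter is at most $2$. By Gromov's theorem \cite{Gr}, a finite cover of $B$ is diffeomorphic to a nilmanifold. This cover is K\"ahler, so it is diffeomorphic to a torus \cite{BG}. Its Albanese map then induces an isomorphism on cohomology. Hence this map has degree one and contracts no subvariety, so it is biholomorphic. This proves Theorem 1.3.\hfill$\#$

\vskip0.3cm\noindent{\bf Proof of Theorem 1.1.} By (D), finitely many smooth families of Fano manifolds, over irreducible bases, contain all Fano manifolds of dimension at most $n$. In each base, the set $U_j$ where $T_F\av{c_1(F)/j}$ is ample is Zariski open. If every $U_j$ is nonempty, then a very general member of the family has nef tangent bundle. Otherwise some $U_j$ is empty.

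Hence there is $\delta_1(n)>0$ such that every Fano manifold $F$ of dimension at most $n$, with $T_F\av{\delta_1c_1(F)}$ nef, deforms to a Fano manifold with nef tangent bundle. A sequence of counterexamples to Theorem 1.1 with $\eps\to0$ would now contradict Theorem 1.3.\hfill$\#$

\vskip0.3cm\noindent{\bf Proof of Corollary 1.2.} Fano manifolds are simply connected, so $\pi_1(M)=\pi_1(B)$. If $\dim B>0$, this group is infinite and $\chi(M)=\chi(F)\chi(B)=0$. With (D), this gives (a). Part (b) holds because Fano manifolds of positive dimension are uniruled.

The base $B$ carries a flat metric, so by Bieberbach's theorems it has finitely many possible diffeomorphism types. The same is true of the fiber by (D). Part (c) follows, using the Serre spectral sequence for the Betti numbers. In (d), Theorem 1.3 shows that $T_M\av{C\eps_ic_1(M)}$ is nef for a sequence $\eps_i\to0$. Hence $T_M$ is nef.\hfill$\#$

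\end{document}
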